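\documentclass[12pt]{article}

\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,amsmath,enumitem}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\eps}{\varepsilon}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}

\begin{document}

\title{Polynomial superdiffusivity of the self-avoiding chain of hard discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that excluded volume changes the size exponent of a planar polymer. For a freely jointed chain of $n$ non-overlapping discs, and for a class of chains with general rotation-invariant steps, we show that the diameter exceeds $n^{1/2+\eps}$ with high probability and that the mean squared end-to-end distance is at least $n^{1+\eps}$. To our knowledge, this is the first such bound for a planar model of self-avoiding walk that does not rely on integrability. The main ingredient is an unfolding operation which loses only a bounded amount of entropy at each macroscopic turn.
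\end{abstract}

\section{Introduction}

The central prediction of Flory's theory of polymers \cite{Flory} is that a chain whose monomers cannot overlap is swollen: its size grows like a larger power of its length than the size of a random walk does. In the plane the exponent is expected to be $3/4$, whatever the microscopic details of the chain \cite{Nienhuis,LSW}. We refer to \cite{MS,BDGS} for the mathematical background.

Rigorous progress on this prediction has come from the integrability of self-avoiding walk on the hexagonal lattice. Using the parafermionic observable of Duminil-Copin and Smirnov \cite{DCS}, Krachun and Panagiotis \cite{KP} bounded the displacement of this walk by $O(n/\log n)$. Recent preprints of OpenAI \cite{OAI1,OAI2} obtain the diameter exponent $3/4$ on the same lattice. Much less is known without integrability. On $\ZZ^2$ the walk is sub-ballistic \cite{DCH,APPP}, and Madras \cite{Madras} bounded its mean squared end-to-end distance from below by $cn^{2/3}$. See also \cite{Lu} for recent progress on the square lattice. For the diameter, packing gives the lower bound $c\sqrt n$. To improve this exponent one has to show that the walk does not fill the plane.

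In this paper we do so for the standard off-lattice model. Fix $\alpha\in(1/\sqrt2,1]$ and a rotation-invariant probability measure on $\{\xi\in\mathbb R^2:\alpha\le|\xi|\le1\}$. Let $\QQ_n$ be the law of the chain $\gamma=(\gamma_0,\dots,\gamma_n)$ which starts at $0$ and has independent steps with this distribution. The chain is \emph{self-avoiding} if
\[
|\gamma_i-\gamma_j|>\alpha\qquad\text{whenever }|i-j|\ge2 .
\]
Let $z_n$ be the probability of this event, and let $\PP_n$ be $\QQ_n$ conditioned on it. The case $\alpha=1$ is the freely jointed chain of tangent hard discs, or pearl necklace; see \cite{SJ} for simulations. The condition $\alpha>1/\sqrt2$ prevents the chain from crossing itself.

\begin{theorem}\label{thm:main}
There is an absolute constant $\eps>0$ such that, for all sufficiently large $n$,
\[
\PP_n\Big[\max_{0\le k\le n}|\gamma_k|\le n^{1/2+\eps}\Big]\le\exp(-n^{1/11})
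\qquad\text{and}\qquad
\EE_n\big[|\gamma_n|^2\big]\ge n^{1+\eps}.
\]
\end{theorem}

The constant $\eps$ that we obtain is extremely small, so the theorem is far from the predicted exponent. The proof also does not cover $\ZZ^2$, because it needs reflections in a large number of directions.

Our main tool is a new form of the unfolding operation of Hammersley and Welsh \cite{HW}. The classical operation reflects a chain at an extreme point. To undo it one must be told where this point was, which costs a polynomial factor for each reflection. We reduce this cost to a constant. Define the \emph{width} of a chain to be the oscillation of its first coordinate. Call a chain \emph{$H$-self-avoiding} if all its subchains of width at most $H$ are self-avoiding. Let $N_r(\gamma)$ be the largest number of edge-disjoint subchains of $\gamma$ of diameter greater than $r$.

\begin{theorem}\label{thm:unfold}
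There is an absolute constant $C$ with the following property. Let $n\ge2$, $m\ge1$ and $H\ge10^4\log n$, and let $\cA$ be a set of $H$-self-avoiding chains with $N_{H/1000}\le m$. Then
\[
\QQ_n[\cA]\le e^{Cm}z_n .
\]
If all chains in $\cA$ have width at least $4H$, then $\QQ_n[\cA]\le e^{Cm}z_n\,\PP_n[|\gamma_n|\ge H]$.
\end{theorem}

Unfolding the zigzags of a walk is an idea used by Duminil-Copin and Hammond \cite{DCH}. The closest work to Theorem~\ref{thm:unfold} is that of Lu \cite{Lu}, who controls the number of ways to fold a square-lattice bridge by reflecting the part between two possible folds. The same planar move appears in Lemma~\ref{lem:exchange}. We combine it with an alternating path argument, in the spirit of the involution principle of Garsia and Milne \cite{GM}, to obtain an exact injection.

The deduction of Theorem~\ref{thm:main} goes as follows. A chain of diameter close to $\sqrt n$ is tightly packed at some scale: either many of its strands run side by side, or its pieces tile regions of the plane. In both cases the position of many pieces can be predicted very accurately from the part of the chain that precedes them. Just before each such piece we unfold the chain in a slightly tilted direction. The predictions allow us to recover all the tilts from the result, so each tilt contributes as much entropy as we wish. The resulting chains are only locally self-avoiding, but by Theorem~\ref{thm:unfold} this costs a bounded amount per piece. Hence tightly packed chains are exponentially rare.

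\section{Notation and first observations}

We write $C,c$ for positive constants, which are absolute unless a dependence is indicated. The closed $R$-neighbourhood of a set $P$ is $B(P,R)$, and $|\cdot|$ also denotes area.

\subsection{Chains and reflections}

We write $\gamma[u,v]=(\gamma_u,\dots,\gamma_v)$, and we identify a chain with the polygonal line through its vertices. We use two elementary facts.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} A point at distance at least $\alpha$ from both ends of a segment of length at most $1$ is at distance at least $\sqrt{\alpha^2-1/4}>1/2$ from the segment. In particular, a self-avoiding chain is a simple arc.
\item\label{G2} If two points lie on the same side of a line, then reflecting one of them in the line does not decrease their distance.
\end{enumerate}

Given a unit vector $e$ and a time $s$, let $\gamma^{(s)}$ be obtained by reflecting $\gamma[s,n]$ in the line through $\gamma_s$ perpendicular to $e$. For fixed $e$, these maps are commuting involutions which preserve $\QQ_n$. Consequently, an injective map which applies to each chain one of finitely many compositions of such reflections preserves measure.

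Each of our arguments uses finitely many directions $e$. After discarding a null set, we may assume that distinct vertices of any chain that occurs have distinct projections on each of them. All sets and choices below are understood to be Borel.

\subsection{Landmarks and extrema}

Let $r\ge1$. The \emph{forward $r$-landmarks} of a chain are time $0$ and then, successively, the first time at which the subchain since the previous landmark has diameter greater than $r$. They are stopping times, and they cut the chain into arcs of diameter at most $r+1$. The \emph{backward $r$-landmarks} are defined in the same way starting from time $n$. The \emph{rank} of a landmark is its number in order of construction. Since the greedy choice is optimal, ranks lie in $\{0,\dots,N_r(\gamma)\}$. Note also that $N_r(\gamma^{(s)})\le N_r(\gamma)+1$.

Let $x_j$ be the first coordinate of $\gamma_j$. A time $t$ is a \emph{$d$-maximum} if there are $p<t<q$ with $x_t=\max_{[p,q]}x$ and $x_p,x_q\le x_t-d$. We define $d$-minima similarly. Let $t_1<\dots<t_k$ be all the $d$-extrema, put $t_0=0$ and $t_{k+1}=n$, and call the subchains $\gamma[t_{i-1},t_i]$ \emph{arms}. The following properties hold because a violation would produce an additional $d$-extremum.
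\begin{enumerate}[label=(E\arabic*)]
\item\label{E1} Maxima and minima alternate. For $1\le i\le k$, the value $x_{t_i}$ is extremal on the two adjacent arms, and these have width at least $d$.
\item\label{E2} As $j$ moves away from $t_i$ along an adjacent arm, $|x_j-x_{t_i}|$ never drops by $d$ or more below an earlier value.
\item\label{E3} If $k=0$, then either all rises or all falls of $x$ are smaller than $d$.
\end{enumerate}

\section{Unfolding at bounded cost}

\subsection{Turns and pivots}

Fix a unit vector $e$ and parameters $r,w\ge1$ and $D\ge r+30w$. Write $X_j=\langle\gamma_j,e\rangle$.

\begin{definition}
Given a time $t_*$, call $X_{t_*}-X_j$ the \emph{depth} of $j$. The chain has a \emph{turn} with \emph{tip} $t_*$ if the following hold.
\begin{enumerate}[label=(T\arabic*)]
\item\label{T1} There are times $p<t_*<q$ of depth greater than $D$ such that all times strictly between them have depth in $[0,D]$.
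\item\label{T2} The subchain $\gamma[p,q]$ is self-avoiding.
\item\label{T3} Every time in $[p,q]$ of depth at most $10w$ lies in the \emph{crown}, which is the maximal interval around $t_*$ on which the depth is at most $D-10w$.
\end{enumerate}
Let $a$ be the last forward $r$-landmark with $a\le p$, and $b$ the first backward $r$-landmark with $b\ge q$. The \emph{label} of the turn consists of the ranks of $a$ and $b$, the integers
\[
k_-=\lfloor (X_{t_*}-X_a)/w\rfloor,\qquad k_+=\lfloor (X_{t_*}-X_b)/w\rfloor ,
\]
and the side (left or right) to which the chain turns at $t_*$.
\end{definition}

Times in $[a,p]\cup[q,b]$ have depth in $(10w,2D)$. Thus $0\le k_\pm<2D/w$, the tip is the maximum of $X$ on $[a,b]$, and \ref{T3} holds on all of $[a,b]$. In particular, a chain has at most one turn with a given label.

Call a time $s\in[a,b]$ \emph{early} if $X_s=\max_{[a,s]}X$ and $\lfloor(X_s-X_a)/w\rfloor=k_-$. Call it \emph{late} if $X_s=\max_{[s,b]}X$ and $\lfloor(X_s-X_b)/w\rfloor=k_+$. Such times have depth less than $w$. Early times are at most $t_*$, and late times are at least $t_*$. A \emph{pivot} is an early time $s$ such that the restriction of $\gamma^{(s)}$ to the crown is self-avoiding. The tip is both early and late, and it is a pivot by \ref{G2}.

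\begin{lemma}\label{lem:exchange}
Let $\gamma$ and $\gamma'$ have turns with the same label, and suppose that $\gamma'=(\gamma^{(s)})^{(t)}$ with $s<t$. If $s$ is early for $\gamma'$ and $t$ is late for $\gamma$, then $t$ is late for $\gamma'$ and $s$ is a pivot of $\gamma$.
\end{lemma}

\begin{proof}
We take $e$ to point to the right. The two chains have the same steps before $s$ and after $t$. Hence they have the same times $a$ and $b$, and $s$ is early and $t$ is late for both. It follows that $[s,t]$ contains both tips and lies in both crowns.

Cut $\gamma'$ at $s$ and $t$ into three arcs $U,W,E$. In this proof $X_s$ and $X_t$ denote the abscissae of $\gamma'_s$ and $\gamma'_t$. Let $U^*$ be the mirror image of $U$ in the line $\{X=X_s\}$, and $E^*$ that of $E$ in $\{X=X_t\}$. Then $\sigma:=\gamma^{(s)}=UWE^*$, while $U^*WE^*$ is a mirror image of $\gamma$.

Suppose that $|\sigma_u-\sigma_v|\le\alpha$ for some $u\le v-2$ in the crown of $\gamma$. By \ref{T2} we have $u<s<v$. The point $\sigma_u$ is to the left of $X_s$, and $\sigma_v$ is to the right of $X_s-w$, so both are within $w+1$ of the line $\{X=X_s\}$. Hence $u$ and $v$ have depth at most $10w$ in $\gamma'$ and lie in its crown. As $\gamma'$ is self-avoiding there, $v>t$.

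If $\sigma_v$ were to the right of $X_s$, then \ref{G2} would give a forbidden pair of vertices in $U^*$ and $E^*$, contradicting \ref{T2} for $\gamma$. If $\sigma_u$ were to the left of $X_t$, we would get such a pair in $U$ and $E$, contradicting \ref{T2} for $\gamma'$. Therefore $X_t<X_s$, and both points lie strictly between the two lines.

Consider the strip $S=\{|X-X_s|\le D-5w\}$, which contains $W$. Follow each of $U,U^*,E,E^*$ away from $W$ and stop it when it first hits $\partial S$. Each is stopped within the range in which \ref{T2} applies. Moreover $\sigma_u$ and $\sigma_v$ remain on the stopped arcs, because $u$ and $v$ lie in the crown. The arcs $U$ and $E$ end on the left side of $S$, and $U^*$ and $E^*$ end on the right side. Since $U^*\subset\{X\ge X_s\}$ and $E\subset\{X\le X_t\}$, the curve $\Gamma=U^*WE$ is a simple crossing of $S$. The arcs $U$ and $E^*$ meet $\Gamma$ only at the points where they are attached.

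A simple closed polygon is oriented according to the side to which it turns at its rightmost vertex. Hence the last entry of the label determines which end of $UWE$ is higher, and likewise for $U^*WE^*$. Since the labels agree, $E$ ends above $U$ if and only if $E^*$ ends above $U^*$. Thus $U$ and $E^*$ lie on opposite sides of $\Gamma$.

The segment $[\sigma_u,\sigma_v]$ therefore meets $\Gamma$, and it can only do so on $W$. Both its ends are at distance at least $\alpha$ from all vertices of $W$. By \ref{G1} it has length greater than $1$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:pivot}
Fix a label. One can assign a pivot $s(\gamma)$ to every chain having a turn with this label, in such a way that $\gamma\mapsto\gamma^{(s(\gamma))}$ is injective.
\end{lemma}

\begin{proof}
It suffices to work within a finite class of chains whose steps differ only in the signs of their $e$-components. We add the chains to the domain of the map one at a time, in order of increasing tip.

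Let $\omega_0$ be the next chain, and let $t$ be its tip. If $\omega_i^{(t)}$ is currently the image of some chain, call that chain $\omega_{i+1}$. The rule $\omega_i\mapsto\omega_{i+1}$ is injective and never produces $\omega_0$. Hence these chains are distinct, and the sequence stops at a chain $\omega_k$ for which $\omega_k^{(t)}$ is not an image.

The pivot $s$ of $\omega_{i+1}$ satisfies $s\le t$, and $s\ne t$ because $\omega_{i+1}\ne\omega_i$. Since $\omega_{i+1}^{(s)}=\omega_i^{(t)}$, Lemma~\ref{lem:exchange} shows inductively that $t$ is late for all these chains, and that $\omega_{i+1}^{(t)}=\omega_i^{(s)}$ is an allowed image of $\omega_i$.

Now send $\omega_i$ to $\omega_{i+1}^{(t)}$ for $i=k-1,k-3,\dots$, and send $\omega_0$ to $\omega_0^{(t)}$ if $k$ is even. All other chains keep their images. The new map is injective.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:unfold}}

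Set $r=H/1000$. We shall unfold all $d$-extrema for a suitable $d\in[H/10,H/5]$.

\medskip\noindent\textbf{Choice of $d$.} Let $k(d)\le m$ be the number of $d$-extrema of $\gamma\in\cA$, and let $A_i$ be the width of the arm $\gamma[t_{i-1},t_i]$. For $1\le i\le k(d)$ put
\[
g_i=\min\{A_i-d,\;A_{i+1}-d,\;H/10\}.
\]
If $A_i<d+u$, then one of the $d$-extrema bounding this arm is not a $(d+u)$-extremum. Hence, for $u\le H/10$, at most $4(k(d)-k(d+u))$ indices have $g_i<u$. The average of this bound over $d\in[H/10,H/5]$ is at most $40um/H$. It follows that
\begin{equation}\label{eq:cost}
\sum_{i:\,g_i\ge100}\log(H/g_i)+\sum_{i:\,g_i<100}\log n
\end{equation}
has average at most $7m$. By Markov's inequality and Fubini's theorem, we may fix $d$ and discard at most half of the measure of $\cA$, so that \eqref{eq:cost} is at most $14m$ on what remains.

\medskip\noindent\textbf{The map.} If $g_i<100$, put $w_i=0$. Otherwise let $w_i$ be the largest power of two not exceeding $g_i/100$, and put $D_i=d+50w_i$. In the latter case $t_i$ is the tip of a turn with parameters $r,w_i,D_i$ in a horizontal direction. Indeed, \ref{T1} follows from \ref{E1}, \ref{T2} from $D_i+1\le H$, and \ref{T3} from \ref{E2}. With $w_0=w_{k+1}=0$ we have
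\begin{equation}\label{eq:margin}
A_i\ge d+100\max\{w_{i-1},w_i\}.
\end{equation}

For $i=k,k-1,\dots,1$, reflect the current chain at a time $s_i$. If $w_i=0$ we take $s_i=t_i$. Otherwise $s_i$ is the pivot given by Lemma~\ref{lem:pivot}. The turn at $t_i$ is still present at this stage, since by \eqref{eq:margin} it ends no later than $s_{i+1}$. Let $\sigma$ be the final chain.

We keep a \emph{record} consisting of $k$, the $w_i$, the labels of the turns, and the times $t_i$ for which $w_i=0$. By Lemma~\ref{lem:pivot}, $\sigma$ and the record determine $\gamma$.

There are at most $e^{Cm}$ records. Indeed, the ranks in the labels are ranks of forward landmarks of $\gamma$ and of backward landmarks of $\sigma$. They form two monotone sequences in $\{0,\dots,2m\}$, which leaves $e^{Cm}$ possibilities. For the remaining data, give the $i$th entry weight $(w_i/H)^3$ if $w_i\ge1$, and weight $n^{-3}$ otherwise. For each $w_i$ there are at most $C(H/w_i)^2$ choices, so the possible values of an entry have bounded total weight. On the other hand, the bound on \eqref{eq:cost} shows that the product of the weights is at least $e^{-Cm}$ for every record that occurs.

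\medskip\noindent\textbf{The image is self-avoiding.} Suppose that $k\ge1$ and, by symmetry, that $t_1$ is a maximum. Put $s_0=0$ and $s_{k+1}=n$, and call $\sigma[s_i,s_{i+1}]$ block $i$. Let $\ell_i$ be the abscissa of $\sigma_{s_i}$. For $1\le i<k$,
\[
\ell_{i+1}-\ell_i\ge A_{i+1}-w_i-w_{i+1}\ge d+98\max\{w_i,w_{i+1}\}.
\]
For $i\ge1$, block $i$ lies to the right of $\ell_i-w_i$. By \ref{E2}, its initial part $\sigma[s_i,t_i]$ lies to the left of $\ell_i+d$; this part is a single point if $w_i=0$. Also, for $i<k$, block $i$ lies to the left of $\ell_{i+1}$, by \ref{E2} and because pivots are early. In particular, non-adjacent blocks are far apart.

Consider two vertices in the same block at distance at most $1$. If the subchain between them had width greater than $H\ge5d$, it would contain a $2d$-extremum. The only $d$-extremum of $\gamma$ inside block $i$ is $t_i$, and $\gamma[s_i,t_i]$ has width less than $2d$. So the subchain has width at most $H$ and is self-avoiding.

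Finally, let $u<s_i<v$ belong to blocks $i-1$ and $i$, with $|\sigma_u-\sigma_v|\le1$. The bounds above show that $u\ge t_{i-1}$, and that in $\gamma$ both $u$ and $v$ have depth at most $2w_i+1$ with respect to $t_i$. By \ref{E2}, all of $[u,v]$ has depth at most $d+2w_i+1$. If $w_i\ge1$, then $[u,v]$ lies in the crown, and $|\sigma_u-\sigma_v|>\alpha$ because $s_i$ is a pivot. If $w_i=0$, then $\gamma[u,v]$ is self-avoiding and we conclude by \ref{G2}.

If $k=0$, then $\sigma=\gamma$, and the argument for a single block applies. This proves the first assertion. For the second, note that by \ref{E2}, \ref{E3} and \eqref{eq:margin}, the horizontal displacement of $\sigma$ is at least $0.98\sum_iA_i-2d$ in absolute value. This exceeds $H$ if $\gamma$ has width at least $4H$.\qed

\section{Predictable chains are rare}

Throughout this section we use parameters
\begin{equation}\label{eq:param}
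\Lambda\ge100,\qquad\rho\ge n^{1/40},\qquad\rho/\Lambda\le h\le100\rho,\qquad0\le\delta\le\rho,\qquad r=10^{-4}h,
\end{equation}
and a tolerance $\tau>0$.

\subsection{Profiles and predictions}

Let $P$ be a simple polygonal arc whose endpoints are at distance at least $20\rho$ from a point $z$. We associate with it a function $f:B(z,10\rho)\to\{-1,1\}$. If $\delta>0$, then $f=1$ exactly on $B(P,\delta)$. If $\delta=0$, then $f$ is either of the two functions which are locally constant off $P$ and change sign across $P$. A \emph{profile} of $P$ at $z$ is the function
\[
y\longmapsto\frac1{\pi\rho^2}\int_{B(y,\rho)}f,\qquad y\in B(z,5\rho).
\]
Such an average of a $\pm1$-valued function is always $(2/\rho)$-Lipschitz. We say that a function $F$ on $B(z,5\rho)$ has \emph{contrast} if it is $(2/\rho)$-Lipschitz and $|F(z)-F(z')|\ge1/\Lambda$ for some $z'$ with $|z-z'|=\rho$.

\begin{definition}
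A \emph{prediction} consists of a stopping time $T$, together with a point $z$ and a function $F$ on $B(z,5\rho)$ which are determined by $\gamma[0,T]$. A self-avoiding chain \emph{fulfils} it on an interval $[T',v]$ with $T'\ge T$ if, for some $u\in[T',v]$:
\begin{enumerate}[label=(\roman*)]
\item the subchain $\gamma[T',u]$, called the \emph{hinge}, has $N_r\le\Lambda$ and has at least two $h$-extrema of its own;
\item $F$ has contrast and $|\gamma_u-z|\le\Lambda\rho$;
\item $\gamma[u,v]$ has a profile at $z$ which differs from $F$ by at most $\tau$ everywhere.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:predict}
For every $\Lambda\ge100$ there is $\tau=\tau(\Lambda)\in(0,1/\Lambda)$ such that the following holds for $n\ge n_0(\Lambda)$ and all parameters as in \eqref{eq:param}. Given a list of $m\ge1$ predictions, let $\cA$ be the event that $N_r(\gamma)\le\Lambda m$ and that $\gamma$ fulfils the predictions, in order, on intervals with disjoint interiors. Then $\PP_n[\cA]\le e^{-\Lambda m}$.
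\end{proposition}

The one obstacle to recovering a tilt from a prediction is that $F$ may be nearly invariant under a rotation. We first show that this can happen around essentially only one point. Let $\eta=1/(100\Lambda)$ and $\zeta\in(0,1)$. We call a point a \emph{centre} of $F$ if there is a rotation $g$ about it, by an angle of absolute value in $[\zeta,1]$, such that $|gy-y|\le\eta\rho$ on $B(z,5\rho)$ and, for one choice of sign,
\begin{equation}\label{eq:centre}
|F(gy)\pm F(y)|\le2\tau\qquad\text{whenever }y,gy\in B(z,5\rho).
\end{equation}

\begin{lemma}\label{lem:centre}
If $\tau$ is small enough in terms of $\Lambda$ and $\zeta$, then any two centres of a function with contrast are at distance at most $h/8$.
\end{lemma}

\begin{proof}
Identify the plane with $\mathbb C$. Suppose that $g_i(y)=c_i+\omega_i(y-c_i)$, $i=1,2$, are two such rotations with $|c_1-c_2|>h/8$. Their commutator is the translation by $v=(1-\omega_1)(1-\omega_2)(c_1-c_2)$, and
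\[
\frac{\zeta^2\rho}{32\Lambda}\le|v|\le4\eta\rho .
\]
Its conjugate by $g_1$ is the translation by $\omega_1v$. These are words of length at most $6$ in which each $g_i$ occurs as often as its inverse, so the signs in \eqref{eq:centre} cancel. Hence a step $\pm v$ or $\pm\omega_1v$ from a point of $B(z,2\rho)$ changes $F$ by at most $12\tau$. With at most $C(\Lambda,\zeta)$ such steps we can go from $z$ to within $|v|$ of $z'$, while staying within $3|v|$ of the segment $[z,z']$. Thus $1/\Lambda\le12\tau\, C(\Lambda,\zeta)+8\eta$, which fails for small $\tau$.
\end{proof}

\subsection{Unfolding in tilted directions}

\begin{proof}[Proof of Proposition~\ref{prop:predict}]
Put $w=10^{-5}h/\Lambda$ and $\bar\psi=10^{-8}\Lambda^{-2}$. We choose $\zeta=\zeta(\Lambda)$ at the end, and then $\tau$ according to Lemma~\ref{lem:centre}. Let $\Psi=(\zeta\ZZ\cap[0,\bar\psi])^m$. For $\psi\in\Psi$, let $e_j$ be the unit vector with argument $\psi_j+\psi_{j-1}$, where $\psi_0=0$. We construct a chain $\sigma$ from each pair $(\gamma,\psi)\in\cA\times\Psi$.

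\medskip\noindent\textbf{Construction.} The $j$th hinge has diameter at most $\Lambda h$. On it, increments in the direction $e_j$ and horizontal increments differ by at most $h/100$. The hinge has an $h$-maximum and an $h$-minimum which are consecutive, so their abscissae differ by at least $h$. Maximise $\langle\cdot,e_j\rangle$ and $\langle\cdot,-e_j\rangle$, respectively, on intervals witnessing these two extrema. This gives times $t_+$ and $t_-$ whose $e_j$-coordinates differ by at least $0.99h$. They satisfy \ref{T1} and \ref{T2} within the hinge, in the directions $e_j$ and $-e_j$, for every $D\in[h/4,h/2]$.

Condition \ref{T3} can fail only if, for some time of depth at most $10w$, the maximal depth between that time and the tip lies in $(D-10w,D]$. Since the hinge has $N_r\le\Lambda$, these maximal depths take at most $\Lambda$ values above $h/8$. So there is a choice of $D\in w\ZZ\cap[h/4,h/2]$ that makes $t_+$ the tip of a turn, and similarly for $t_-$.

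Let $F_j$ be the $j$th predicted function. By Lemma~\ref{lem:centre}, one of the two lines perpendicular to $e_j$ through $\gamma_{t_+}$ and $\gamma_{t_-}$ is at distance greater than $h/8$ from every centre of $F_j$. We select the corresponding turn.

Now for $j=m,\dots,1$, reflect the current chain at the pivot $s_j$ which Lemma~\ref{lem:pivot} assigns to the selected turn. At this stage the $j$th hinge is still in its original position. The line of reflection is within $w$ of the tip, so it contains no centre of $F_j$. Let $\sigma$ be the final chain. It has $N_r(\sigma)\le(\Lambda+1)m$.

\medskip\noindent\textbf{The image is $(h/10)$-self-avoiding.} The arc of $\gamma$ between $s_j$ and $s_{j+1}$ has been moved by a product of $j$ reflections. By our choice of the $e_i$, this product acts on arguments as $\theta\mapsto\theta-2\psi_j$ or $\theta\mapsto\pi+2\psi_j-\theta$. It therefore moves the horizontal axis by an angle of at most $2\bar\psi$.

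In $\gamma$, the $e_j$-coordinates of the two vertices adjacent to the $j$th crown differ from that of $\gamma_{s_j}$ by at least $h/4-11w$. So in $\sigma$ these vertices are at horizontal distance greater than $h/10$ from $\sigma_{s_j}$. Hence a subchain of $\sigma$ of width at most $h/10$ either lies within a crown or has no $s_j$ in its interior. In both cases it is self-avoiding. By Theorem~\ref{thm:unfold}, the set of all possible images has $\QQ_n$-measure at most $e^{C\Lambda m}z_n$.

\medskip\noindent\textbf{Recovering the tilts.} For each $j$ we record the sign of the selected direction $\pm e_j$, the value of $D$, and the label of the turn. We also record the ranks of the backward landmark arcs of $\sigma$ which contain the times $u_j$ and $v_j$ from the definition of fulfilment. All ranks form monotone sequences bounded by $(\Lambda+1)m$. So there are at most $C(\Lambda)^m$ records, a bound which does not depend on $\zeta$.

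We claim that $\sigma$ and the record determine $(\gamma,\psi)$. Suppose that $(\gamma',\psi')$ gives the same chain and record. If $\psi=\psi'$, then $\gamma=\gamma'$ by Lemma~\ref{lem:pivot}. Otherwise let $j$ be the first index with $\psi_j\ne\psi'_j$. By Lemma~\ref{lem:pivot}, undoing reflections $1,\dots,j-1$ gives the same chain $\chi$ in both cases. It agrees with $\gamma$ up to time $s_j$ and with $\gamma'$ up to time $s'_j$. Therefore $\gamma$ and $\gamma'$ have the same $j$th predicted point $z$ and function $F$, and the same landmark point $\gamma_a$ for the $j$th turn.

Let $\theta$ and $\theta'$ be the two reflections of the plane used at step $j$, and let $g=\theta'\theta$. This is a rotation by the angle $2(\psi'_j-\psi_j)$ about a point lying on both lines of reflection. We show that this point is a centre of $F$, which contradicts the construction.

With the origin at $\gamma_a$, we have $\theta y=y-2(\langle y,e\rangle-\lambda)e$, where $e=\pm e_j$ and $0\le\lambda\le h$, and similarly for $\theta'$. Since the records agree, $|e-e'|\le\bar\psi$ and $|\lambda-\lambda'|\le w$. Points of $B(z,5\rho)$ are within $200\Lambda\rho$ of $\gamma_a$. For such points,
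\[
|gy-y|=|\theta y-\theta'y|\le2w+4\bar\psi(200\Lambda\rho+h)\le\eta\rho .
\]

Next, $\gamma[u_j,v_j]=\theta\chi[u_j,v_j]$ and $\gamma'[u'_j,v'_j]=\theta'\chi[u'_j,v'_j]$. Since the records agree, the arcs of $\chi$ between $u_j$ and $u'_j$, and between $v_j$ and $v'_j$, have diameter at most $r+1\le\rho$. Thus $g^{-1}\gamma'[u'_j,v'_j]$ coincides with $\gamma[u_j,v_j]$ except within distance $\rho$ of the endpoints of the latter. In particular they coincide in $B(z,11\rho)$. So, up to a global sign, the profile of $\gamma'[u'_j,v'_j]$ at $gy$ equals that of $\gamma[u_j,v_j]$ at $y$. Both profiles are within $\tau$ of $F$, and \eqref{eq:centre} follows. This proves the claim.

\medskip
Summing over $\psi$ and over records, we obtain
\[
(\bar\psi/\zeta)^m\,\QQ_n[\cA]\le C(\Lambda)^me^{C\Lambda m}z_n .
\]
The proposition follows by taking $\zeta$ small enough in terms of $\Lambda$.
\end{proof}

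\section{Polynomial superdiffusivity}

In this section a \emph{scale} is a power of two $R\ge1$. We define nested partitions $\cP_R$ of $\gamma$ into subchains, called pieces. For $R\ge n$ there is a single piece. For smaller $R$, we obtain $\cP_R$ by cutting each piece of $\cP_{2R}$ at its own forward $R$-landmarks. The cut times are stopping times, and the pieces have diameter at most $2R$.

Let $M_R$ be the number of pieces of $\cP_R$, and let $A(R)=|B(\gamma,R)|$. All but at most $M_{2R}$ of the pieces have diameter greater than $R$. Hence, for a self-avoiding chain,
\begin{equation}\label{eq:basic}
N_{2R}\le M_R\le1+\frac{2n}R,\qquad\frac n3\le A(R)\le30R^2M_R .
\end{equation}
The ratio $R^2M_R/A(R)$ measures how many pieces pass through a typical visited box. We first bound this ratio. We then show that $R^2M_R$ cannot remain comparable to a fixed value of $A$ over many consecutive scales.

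\subsection{Crowded scales}

Call a scale $R\ge2^{30}$ \emph{regular} if
\[
R'^2M_{R'}\le R^2M_R\max\{R/R',R'/R\}^{1/2}\qquad\text{for all scales }R'\in[2^{-30}R,2^{30}R].
\]

\begin{lemma}\label{lem:crowd}
There are constants $K_0,M_0\ge1$ and $c>0$ such that, for $n$ large, every scale $R\ge n^{1/30}$ and every $M\ge M_0$,
\[
\PP_n\big[R\text{ is regular},\ M_R=M,\ R^2M\ge K_0A(R)\big]\le e^{-cM}.
\]
\end{lemma}

\begin{proof}
Set $L=2^{30}$, $b=R/4$, $h=b/2$, $\rho=b/100$, $\delta=0$ and $r=10^{-4}h$. On the event in question,
\[
M_{2R}\le M/2,\qquad M_{LR}\le2^{-15}M/L,\qquad N_r\le M_{2^{-18}R}\le2^{45}M .
\]
Divide the plane into vertical strips by the lines $\{x=kb\}$, $k\in\ZZ$. A \emph{crossing} is a minimal subarc of $\gamma$ joining the two sides of a strip. There are at most $N_r$ crossings. At least $M/2$ pieces of $\cP_R$ have diameter greater than $R$, and each of them crosses a vertical strip or an analogous horizontal one. By symmetry, at the cost of a factor $2$, we may assume that there are at least $M/4$ crossings.

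\medskip\noindent\textbf{Hinges.} Cut $\gamma$ at the first vertex after every $(100L)$th crossing. This gives at least $M/(400L)-1$ complete blocks. Discard those with a cut time of $\cP_{LR}$ in their interior, and those with $N_r>2^{60}L$. At least $M/(500L)$ blocks remain.

Each remaining block has diameter at most $2LR$, so its crossings belong to at most $10L$ strips. Choose a strip which it crosses at least ten times, and \emph{select} the last of these crossings. Let $\gamma[u,v]$ be the smallest subchain containing the selected crossing. The part of the block before $u$ has at least two $h$-extrema and will serve as a hinge.

\medskip\noindent\textbf{Neighbours.} The crossings of a strip are ordered from bottom to top. Divide each strip into $b\times b$ squares, and assign each selected crossing to the square containing its left end. At most $A(R)/b^2\le16M/K_0$ squares are used. The crossings assigned to one square are consecutive among the selected crossings of that strip, and they lie in a rectangle of area $20Lb^2$. So at most $2\cdot10^5L/\tau$ of the regions between consecutive ones have area greater than $\tau\rho^2$.

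If $K_0$ is large enough in terms of $\tau$, there are therefore at least $M/(1000L)$ pairs of consecutive selected crossings, assigned to the same square, which enclose area at most $\tau\rho^2$. In each pair, call the crossing that is earlier in time the \emph{reference} of the later one. Each crossing belongs to at most two pairs, so we can find $m=\lfloor M/(2000L)\rfloor$ distinct selected crossings with a reference.

\medskip\noindent\textbf{Predictions.} Given the number of a reference in the time order of all crossings, let $T$ be the first integer time at which it is complete. Consider the function on its strip which equals $1$ above it and $-1$ below it. Its averages over discs of radius $\rho$ centred on the middle line of the strip pass from $-1$ to $1$ within $1200L$ steps of length $\rho$. So, by a fixed rule, we can choose a point $z$ on this line at which one step changes the average by at least $1/(600L)$. Let $F$ be the corresponding profile at $z$.

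The later crossing has a profile within $\tau$ of $F$, and $|\gamma_u-z|\le2000L\rho$. Its block begins no earlier than $T$. Thus, if $\Lambda$ is a large absolute constant, then $N_r\le\Lambda m$ and $\gamma$ fulfils all $m$ predictions.

\medskip\noindent\textbf{Counting lists.} We claim that only $e^{CM}$ lists of predictions arise. A list is determined by the sequence of strips crossed, the vertical order of the crossings in each strip, and a bounded amount of information for each crossing. The sequence of strips is determined by one sign for each crossing.

To count the vertical orders we use the usual encoding of meanders by non-crossing matchings. For each line $\{x=kb\}$, consider the maximal subarcs of $\gamma$ in the open double strip around it which touch the line. Their ends on the boundary of the double strip are exactly the outer ends of the crossings of its two halves. As these subarcs are disjoint, they define a non-crossing partial matching of the ends, which is encoded by a word in three letters. Two crossings that are consecutive in time are joined by such a subarc. Hence these words, together with the vertical position of the first crossing, determine all the vertical orders. This proves the claim.

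We now choose $\Lambda$ large enough, then $\tau=\tau(\Lambda)$, and then $K_0$. Proposition~\ref{prop:predict} bounds the probability by $2e^{CM-\Lambda m}\le e^{-cM}$.
\end{proof}

\subsection{Filled scales}

\begin{lemma}\label{lem:fill}
For every $K\ge1$ there is an integer $L\ge2$ such that, for $n$ large, the following event has $\PP_n$-probability at most $\exp(-n^{1/3})$: there is a scale $R_0\in[n^{1/8},n^{1/5}]$ with
\[
R^2M_R\le KA(R_0)\qquad\text{for all scales }R\in[R_0,2^LR_0].
\]
\end{lemma}

\begin{proof}
Fix $R_0$ and a power of two $V$ with $V\le A(R_0)<2V$. There are $O(\log^2n)$ choices. After replacing $K$ by $\lceil2K\rceil$, we have $R^2M_R\le KV$ throughout the range.

We need one geometric observation. Let $1\le\delta\le h\le\rho$, and let $q$ be a chain of diameter at most $2\rho$ which has at most one $h$-extremum in each of the two coordinates. By \ref{E3}, it splits into at most three arcs, each within distance $Ch$ of a curve that is monotone in both coordinates. Hence
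\begin{equation}\label{eq:thin}
|B(q,\delta)|\le C_0\rho h
\end{equation}
for an absolute constant $C_0$.

\medskip\noindent\textbf{Constants.} Let $K_1=10^3K$, $J=2^{18}K_1$ and $\mu_0=1/(8J)$. For $l=0,\dots,J-1$, given $\mu_l$, choose negative powers of two $t'_l\le t_l$ with
\[
t_l\le\frac{\mu_l}{1000},\qquad C_0t_lt'_l<\frac{\mu_lt_l^3}{4K_1}.
\]
Then choose $\Lambda_l$ sufficiently large in terms of $K,\mu_l,t_l,t'_l$, and put
\[
\tau_l=\tau(\Lambda_l),\qquad\mu_{l+1}=\frac{\tau_lt_l^2}{2J}<\mu_l .
\]
Finally let $\beta=2^{-15}\min_lt'_l$ and $\kappa=\mu_J/(2\cdot10^4)$.

\medskip\noindent\textbf{Finding a tiling.} For scales $\delta\le R'$ in the range, let
\[
S(R',\delta)=\sum_{P\in\cP_{R'}}|B(P,\delta)|\le30\delta^2M_\delta\le30KV .
\]
Put $R_i=\beta^{-2i}R_0$, and colour each pair $i<j$ by $\lfloor S(\beta R_j,R_i)/(\kappa V)\rfloor$. The number of colours depends only on $K$. If $L$ is large enough, Ramsey's theorem gives a monochromatic triple $i<j<k$ with $R_k\le2^LR_0$. Fix this triple, and set $\delta=R_i$, $R=R_j$ and $R'=\beta R_k$. Then
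\[
S(R',R)-S(R',\delta)\le\kappa V,\qquad S(\beta R,\delta)-S(R',\delta)\le\kappa V .
\]
For $P\in\cP_{R'}$, let $Z_P$ consist of $B(P,R)\setminus B(P,\delta)$ together with all points that are within $\delta$ of at least two pieces of $\cP_{\beta R}$ contained in $P$. The last display gives $\sum_P|Z_P|\le2\kappa V$.

Call the pieces of $\cP_{R/64}$ \emph{small}. Consider pairs $(P,y)$, where $P\in\cP_{R'}$ and $y\in(R/8)\ZZ^2$ is within $R/8$ of $P$. The discs $B(y,2R)$ cover $B(\gamma,R)$, so there are at least $V/(13R^2)$ pairs. Let $Q_l$ be the axis-parallel square with centre $y$ and side $(1+l/J)R/2$, so that $Q_J\subset B(P,R)$. Call the pair \emph{good} if
\begin{enumerate}[label=(\alph*)]
\item\label{good a} $|Z_P\cap Q_J|\le\mu_JR^2$, and
\item\label{good b} for each power of two $t\in[\beta,1/64]$, the small pieces of $P$ which meet $B(y,R)$ contain in total at most $K_1t^{-3}$ pieces of $\cP_{tR}$.
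\end{enumerate}
A point lies in at most $81$ of the squares $Q_J$, and a small piece meets at most $400$ of the discs $B(y,R)$. By Markov's inequality, \ref{good a} fails for at most $V/(120R^2)$ pairs, and \ref{good b} fails for at most $\sum_t400KVt/(K_1R^2)\le V/(80R^2)$ pairs. So at least $V/(20R^2)$ pairs are good.

\medskip\noindent\textbf{The last tile.} Fix a good pair. By \ref{good b}, at most $J$ small pieces of $P$ come within $\delta$ of $Q_J$. For $0\le l\le J$, let $p_l$ be the last small piece of $P$ with $|B(p_l,\delta)\cap Q_l|\ge\mu_lR^2$. The piece $p_0$ exists by \ref{good a}, and the sequence is non-decreasing in time. Hence $p_l=p_{l+1}=:p$ for some $l<J$.

We drop the index $l$ from $\mu,t,t',\Lambda,\tau$, and put $\rho=tR$ and $h=t'R$. The $\delta$-neighbourhood of the part of $P$ after $p$ covers an area of at most
\begin{equation}\label{eq:later}
J\mu_{l+1}R^2=\tau\rho^2/2
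\end{equation}
in $Q_{l+1}$.

Call a piece of $\cP_\rho$ contained in $p$ \emph{fat} if its $\delta$-neighbourhood has area at least $\mu t^3R^2/(4K_1)$. By \ref{good b}, the other pieces account for an area of at most $\mu R^2/4$, so a fat piece exists. Let $\gamma[T,u]$ be the first one, and let $v$ be the final time of $p$. By \eqref{eq:thin}, $\gamma[T,u]$ has at least two $h$-extrema in one of the two coordinates. By \ref{good b} at scale $2^{-15}h$, it has $N_r\le\Lambda$, where $r=10^{-4}h$. It will serve as a hinge.

Remove from $Q_l$ the two horizontal bands of half-width $30\rho$ around $\gamma_u$ and $\gamma_v$. They take up area at most $0.12\mu R^2$, and they contain the $\delta$-neighbourhood of the hinge. So $B(\gamma[u,v],\delta)$ covers at least $\mu R^2/2$ of what remains. At most $2t^{-2}$ discs of radius $\rho$ with centres in $\rho\ZZ^2$ meet $Q_l$. One of them therefore contains an area of at least $\mu\rho^2/4$ of this set.

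Another of these discs in the same row misses $B(p,\delta)$, since $p$ has diameter at most $R/32$. So there is a grid point $z$ in this row, within $2\rho$ of $Q_l$, such that the profile of $\gamma[u,v]$ changes by at least $\mu t/10$ between $z$ and an adjacent grid point. Both $\gamma_u$ and $\gamma_v$ are at distance at least $29\rho$ from $z$. Moreover $|\gamma_u-z|\le R/2$ and $B(z,10\rho)\subset Q_{l+1}$.

Let $P^-$ be the part of $P$ before time $T$. Let $F$ be the average, over discs of radius $\rho$, of the function which equals $-1$ on $B(P^-,\delta)$ and $1$ elsewhere. Given $z$, it is determined by $\gamma[0,T]$. Consider a point of $B(z,10\rho)$. If it lies in both $B(P^-,\delta)$ and $B(\gamma[u,v],\delta)$, then it belongs to $Z_P$. If it lies in neither, then it belongs to $Z_P$ or is counted in \eqref{eq:later}. These points have total area at most $\tau\rho^2$. Hence the profile of $\gamma[u,v]$ is within $\tau$ of $F$. Since $\mu t/10-2\tau\ge1/\Lambda$, the function $F$ has contrast. Thus $\gamma$ fulfils the prediction $(T,z,F)$ within $p$, possibly with the two coordinates exchanged.

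\medskip\noindent\textbf{Counting lists.} A small piece arises from at most $400$ good pairs. So, for some $l$ and one of the two coordinates, we obtain predictions fulfilled within
\[
m=\Big\lfloor\frac V{16000JR^2}\Big\rfloor\ge c(K)\,n^{3/5}
\]
distinct small pieces. The list is specified by the positions of the hinges in $\cP_\rho$ and by the position of each $z$ relative to the grid point nearest to $\gamma_T$. As $\Lambda$ was chosen large in terms of $K,t,t'$, there are at most $2^{M_\rho}(3/t)^{2m}\le e^{\Lambda m/2}$ lists, and $N_r\le M_{2^{-15}h}\le\Lambda m$. Proposition~\ref{prop:predict} gives the bound $e^{-\Lambda m/2}$. A union bound over $R_0$, $V$, the triple, $l$ and the coordinate completes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Let $\Delta$ be the diameter of $\gamma$, so that $c\sqrt n\le\Delta\le n$. For $M_*\ge\max\{M_0,2^{45}\}$, let $\cG(M_*)$ be the event that every regular scale $R\ge n^{1/30}$ with $M_R\ge M_*$ satisfies $R^2M_R\le K_0A(R)$. By Lemma~\ref{lem:crowd},
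\begin{equation}\label{eq:G}
\PP_n[\cG(M_*)^c]\le Ce^{-cM_*}\log n .
\end{equation}

We claim that on $\cG(M_*)$, every scale $R_1\in[n^{1/8},\Delta]$ satisfies
\begin{equation}\label{eq:allscales}
R_1^2M_{R_1}\le\max_{R\le\Delta}\ \big(K_0A(R)+M_*R^2\big)\min\{1,R_1/R\}^{1/2}.
\end{equation}
Indeed, let $R\le\Delta$ be a scale which maximises $R^2M_R\min\{R/R_1,R_1/R\}^{1/2}$. By \eqref{eq:basic}, the maximum is at least $n/90$, while $R^2M_R\le3nR$. Hence $R\ge cR_1^{1/3}\ge n^{1/30}$. If $M_R<M_*$, then \eqref{eq:allscales} follows. Otherwise $R$ is regular: the required inequality holds for $R'\le\Delta$ by maximality, and for $R'>\Delta$ because $M_{R'}=1\le2^{-45}M_R$. So $R^2M_R\le K_0A(R)$, and \eqref{eq:allscales} follows again.

\medskip\noindent\textbf{The diameter.} Let $L$ be given by Lemma~\ref{lem:fill} for $K=3K_0$, and put $\eps_0=1/(100L)$. Suppose that $\cG(n^{1/10})$ occurs and that $\Delta\le n^{1/2+\eps_0}$. Let $R_0$ maximise $A(R)R^{-1/L}$ over scales $R\in[n^{1/8},\Delta]$. Since $n/3\le A(R)\le4\pi\Delta^2$ in this range,
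\[
R_0\le2n^{1/8}(40n^{2\eps_0})^L\le n^{1/5}.
\]
Let $R_1\in[R_0,2^LR_0]$ be a scale. By the choice of $R_0$ and the monotonicity of $A$, we have $A(R)\min\{1,R_1/R\}^{1/2}\le2A(R_0)$ for every scale $R\le\Delta$. Hence \eqref{eq:allscales} gives
\[
R_1^2M_{R_1}\le2K_0A(R_0)+n^{1/10}\Delta^{3/2}R_1^{1/2}\le3K_0A(R_0),
\]
because the second term is $o(n)$. Thus the event of Lemma~\ref{lem:fill} occurs. Together with \eqref{eq:G}, this shows that for $n$ large
\begin{equation}\label{eq:diam}
\PP_n[\Delta\le n^{1/2+\eps_0}]\le\exp(-n^{1/11}).
\end{equation}
Since $\max_k|\gamma_k|\ge\Delta/2$, the first assertion follows with $\eps=\eps_0/2$.

\medskip\noindent\textbf{The endpoint.} Take $M_*=\sqrt{\log n}$. By \eqref{eq:G} and \eqref{eq:diam}, with probability tending to one, $\cG(M_*)$ occurs and $\Delta>n^{1/2+\eps_0}$. On this event let $H$ be the scale with $8H\le\Delta<16H$. Applying \eqref{eq:allscales} with $R_1=H/2048$ gives
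\[
N_{H/1000}\le M_{H/2048}\le C\sqrt{\log n}.
\]
There are $O(\log n)$ possible values of $H$, and one of the two coordinates oscillates by at least $\Delta/2$. By symmetry, there is therefore a deterministic $H\ge n^{1/2+\eps_0}/16$ such that, with probability at least $c/\log n$, the chain has width at least $4H$ and $N_{H/1000}\le C\sqrt{\log n}$. The second assertion of Theorem~\ref{thm:unfold} yields
\[
\PP_n[|\gamma_n|\ge H]\ge\exp(-C\sqrt{\log n}).
\]
Hence $\EE_n[|\gamma_n|^2]\ge n^{1+2\eps_0-o(1)}$, which completes the proof.\qed

\end{document}
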